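\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
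\newcommand{\sF}{\mathsf{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tw}{Tw}

\begin{document}

\title[Automorphisms of quantum groups]{Automorphisms of quantum groups via cyclic quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum groups, automorphisms, quiver varieties, dual canonical basis, spherical objects}

\begin{abstract}
We determine all algebra automorphisms of the quantized enveloping algebras of type $ADE$, over any field and for any parameter that is not a root of unity. Modulo an explicit group of Cartan twists, the automorphism group is the quotient of the braid group by the full twist, extended by the diagram automorphisms. Consequently, Qin's basis of the whole quantum group depends, up to scalars, only on the algebra structure.

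The proof shows that the possible images of a Chevalley generator are real elements of this basis, and identifies them with the spherical objects of the $2$-Calabi--Yau category of the Dynkin diagram.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History}

Let $\mathfrak g$ be a simple Lie algebra with Dynkin diagram $\Gamma$ of type $ADE$. Let $\Bbbk$ be a field, and assume that $q\in\Bbbk^\times$ is not a root of unity. Every construction of a canonical basis in $U=U_q(\mathfrak g)$ starts from a system of Chevalley generators. To know how much depends on this choice, one has to know all such systems, that is, the group $\Aut(U)$ of $\Bbbk$-algebra automorphisms.

\subsubsection*{One-half quantum group}
For $U^+$ the answer was conjectured by Andruskiewitsch and Dumas and proved by Yakimov \cite{Yak}. An automorphism can only rescale the generators $E_i$ and permute them by a symmetry of $\Gamma$. Hence the lines spanned by the canonical basis, or by its dual, are invariants of the algebra $U^+$.

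\subsubsection*{Whole quantum group}
Building on Bridgeland \cite{Bri} and Hernandez--Leclerc \cite{HL}, Qin \cite{Qin} realized $U$ through perverse sheaves on cyclic quiver varieties. He obtained a positive basis $\mathbf B$ which extends the dual canonical bases of the two halves. Berenstein and Greenstein \cite{BG} constructed a basis algebraically. Lu and Pan \cite{LP} showed that the two bases agree, and that they are stable under Lusztig's braid group action.

This action shows that $U$ is much less rigid than $U^+$. Its Hopf algebra automorphisms are known \cite{CM}. Its algebra automorphisms were found by Alev and Chamarie \cite{AC} for $\mathfrak{sl}_2$. To our knowledge, the problem has remained open for every other $\mathfrak g$. The methods used for $U^+$ rely on a connected grading, which $U$ does not have.

\subsection{Main construction and result}

Let $\cK\subset\Aut(U)$ be the group of \emph{Cartan twists}. These multiply each generator by a unit, and are listed in \eqref{eq:twist}. Let $\Br$ be the braid group of $\Gamma$, and $\Delta\in\Br$ the lift of the longest element of the Weyl group.

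\begin{Thm*}
The group $\Aut(U)$ is generated by the Cartan twists, Lusztig's automorphisms and the diagram automorphisms. There is an exact sequence
\[
1\to\cK\to\Aut(U)\to(\Br/\langle\Delta^2\rangle)\rtimes\Aut(\Gamma)\to1 .
\]
\end{Thm*}

Together with \cite{LP}, this implies that every automorphism permutes the lines spanned by $\mathbf B$.

The theorem does not mention quiver varieties, but its proof rests on them. Let $\phi\in\Aut(U)$ and $a=\phi(E_i)$. There are three steps.

1) The characters of cyclic quiver varieties embed $U$ in a quantum torus. We show that vertices of Newton polytopes never cancel in a linear combination of elements of $\mathbf B$. On the other hand, conjugation by $a$ is diagonalizable, and this forces the Newton polytopes of the powers of $a$ to be minimal. Hence all these powers are proportional to basis elements.

2) We show that a basis element with this property comes from a rigid module. The tool is the wall-crossing between the two opposite stability conditions for cyclic quiver varieties.

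3) The rigid module lifts to a spherical object of a $2$-Calabi--Yau category. The objects attached to the $\phi(E_i)$ form a configuration of type $\Gamma$, and a braid moves it to the standard configuration.

The precise statements are in Section \ref{sec:results}.

\subsection{Remarks}

The non-cancellation in step 1 is an analog of the valuative independence of theta functions \cite{CMMM}. Our proof is different and uses quantum loop algebras.

Step 2 is a cyclic form of one implication in the conjectural relation between real basis elements and rigid modules \cite{GS,LM}; see \cite{Dro,Sak} for recent related work. It uses the methods of \cite{Rei,KS,BBS,ER}, a dimension count in the style of \cite{CB}, and Asai's argument on chambers \cite{Asa}.

The classification of spherical objects in step 3 is known \cite{IU,BDL,HW}. We include a short proof of the version we need.

We do not treat non-simply-laced types or roots of unity. The results of \cite{LP} are used only in Section \ref{sec:basis}.

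\section{Preliminaries}

\subsection{Quantum groups}

Let $I$ be the vertex set of $\Gamma$, $h$ the Coxeter number, and $\Phi\subset\Z^I$ the root system, with $(\alpha_i,\alpha_j)=a_{ij}$. The algebra $U$ is generated by $E_i,F_i$ and the group $\{K_\lambda\}_{\lambda\in\Z^I}$, subject to the quantum Serre relations and
\[
K_\lambda E_i=q^{(\lambda,\alpha_i)}E_iK_\lambda,\quad K_\lambda F_i=q^{-(\lambda,\alpha_i)}F_iK_\lambda,\quad [E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q-q^{-1}},
\]
where $K_i=K_{\alpha_i}$. We refer to \cite{Jan,Lus} for its basic properties. Our description of $\Aut(U)$ descends from field extensions, so we assume $q^{1/2}\in\Bbbk$.

Filter $U$ by $\deg E_i=\deg F_i=1$ and $\deg K_\lambda=0$. Then $\gr U$ is a domain, so the units of $U$ are the elements $cK_\lambda$. We write $u\sim u'$ if $u'\in U^\times u$.

Finite-dimensional modules of type $1$ separate the elements of $U$ \cite[5.11]{Jan}. On them, Lusztig's automorphism $T_i$ is conjugation by a universal expression in $E_i,F_i,K_i$. The $T_i$ define an action $b\mapsto T_b$ of $\Br$.

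A \emph{Cartan twist} is an automorphism
\begin{equation}\label{eq:twist}
K_i\mapsto\varsigma_iK_i,\qquad E_i\mapsto c_iK_{s\alpha_i}E_i,\qquad F_i\mapsto\varsigma_ic_i^{-1}F_iK_{-s\alpha_i},
\end{equation}
where $\varsigma_i=\pm1$, $c_i\in\Bbbk^\times$, and $s$ is a self-adjoint endomorphism of $\Z^I$. When all $\varsigma_i=1$, it multiplies each element of weight $\beta$ by a scalar multiple of $K_{s\beta}$.

\begin{Lem}\label{lem:elem}
Let $\phi\in\Aut(U)$.
\begin{enumerate}
\item[(i)] There is an isometry $g$ of $\Z^I$ such that $\phi(K_i)=\pm K_{g\alpha_i}$ and $\phi(E_i)$ has weight $g\alpha_i$.
\item[(ii)] If $\phi(E_i)\sim E_i$ for all $i$, then $\phi\in\cK$.
\item[(iii)] If $|I|>1$ and $\phi(E_j)\sim E_k$, then $\gamma\phi T_j=T_k\gamma\phi$ for some $\gamma\in\cK$.
\item[(iv)] Let $a=\phi(E_i)$. In any skew field containing $U$, each element of $U$ is a finite sum of elements $b_n$, $n\in\Z$, with $ab_n=q^nb_na$.
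\end{enumerate}
\end{Lem}

\begin{proof}
(i) We have $\phi(K_\lambda)=c_\lambda K_{g\lambda}$ with $g\in GL(\Z^I)$. So $\phi(E_i)$ and $\phi(F_i)$ have weights $\pm\beta_i$, where $(g\lambda,\beta_i)=(\lambda,\alpha_i)$. The counit kills them, whence $c_{\alpha_i}=\pm1$. By the representation theory of $U_q(\mathfrak{sl}_2)$, the reflection $\lambda\mapsto\lambda-(g\alpha_i,\lambda)\beta_i$ permutes the weights $\Phi\cup\{0\}$ of the adjoint module. It is therefore orthogonal, and $\beta_i$ is proportional to $g\alpha_i$. Since the lattice is even and $(g\alpha_i,\beta_i)=2$, we get $\beta_i=g\alpha_i$.

(ii) Let $(E,F,K)$ be a quantum $\mathfrak{sl}_2$-triple acting on a finite-dimensional weight module. Then $F$ is determined by $E$ and $K$. Indeed, let $y$ lower weights by $2$ and commute with $E$. If $x$ is a lowest weight vector of weight $-n$, then $E^{n+1}yx=0$, so $yx=0$. Thus $y=0$.

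It follows that $\phi$ has the form \eqref{eq:twist} for some endomorphism $s$. For $i\ne j$, the relation $[E_i,F_j]=0$ gives $(s\alpha_i,\alpha_j)=(\alpha_i,s\alpha_j)$.

(iii) Choose $\varpi\in\Z^I$ with $(\varpi,\alpha_k)=1$. For any $\lambda$, the self-adjoint map
\[
x\mapsto(\varpi,x)\lambda+(\lambda,x)\varpi-(\lambda,\alpha_k)(\varpi,x)\varpi
\]
sends $\alpha_k$ to $\lambda$. So we can choose $\gamma$ such that $\gamma\phi(E_j)=E_k$ and all signs in (i) for $\gamma\phi$ are $+$. Then $\gamma\phi$ preserves modules of type $1$ and, as in (ii), sends $(E_j,F_j,K_j)$ to $(E_k,F_k,K_k)$.

(iv) We may take $\phi=1$. The sums in question form a subalgebra, which contains $E_i^{\pm1}$, the $K_\lambda$, and the $F_j$ for $j\neq i$. It contains the $E_j$ by the Serre relations. It contains $F_i$ because the $i$-th Casimir element commutes with $E_i$.
\end{proof}

\subsection{Cyclic quiver varieties}

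Fix an orientation $Q$ of $\Gamma$, and $\xi:I\to\Z$ with $\xi(k)=\xi(i)+1$ for each arrow $k\to i$. Let $\hat I$ be the set of $(i,a)\in I\times\Z/2h$ with $a\equiv\xi(i)$ modulo $2$. Let $J$ be its complement, and put $\sigma(i,a)=(i,a-1)$. Define $C:\Z^J\to\Z^{\hat I}$ by
\[
Ce_{i,a}=e_{i,a+1}+e_{i,a-1}-\sum_{j:\,a_{ij}=-1}e_{j,a}.
\]
For dimension vectors $u,d$, put $|d|=\sum d(i,a)$ and
\begin{gather*}
(u|d)_k=\sum_{i,a} u(i,a)d(i,a+k),\qquad b(u,d)=\sum_{a_{ij}=-1}\sum_au(i,a)d(j,a-1),\\
\langle u,d\rangle=(u|d)_0-b(u,d)+(u|d)_{-2}.
\end{gather*}

Let $V,W$ be complex graded spaces of dimensions $v\in\N^J$ and $w\in\N^{\hat I}$. Consider triples $(B,\alpha,\beta)$ of maps of degree $-1$. Here $B$ is a representation of the double quiver on $V$, and $\alpha:W\to V$, $\beta:V\to W$ preserve the $I$-grading. We impose
\[
\mu(B)+\alpha\beta=0,\qquad\text{where }\mu(B)=\sum_{e\in Q}[B_e,B_{\bar e}].
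\]
A triple is \emph{stable} if $\ker\beta$ contains no nonzero subrepresentation, and \emph{costable} if the image of $\alpha$ generates $V$. The quotients of these two loci by $G_v=\prod GL(V(i,a))$ are the cyclic quiver varieties $\cM^+(v,w)$ and $\cM^-(v,w)$. They are smooth of pure dimension
\[
D(v,w)=(w|v)_{-1}+(v|w)_{-1}-\langle v,v\rangle .
\]
Transposition, together with $a\mapsto-a$, exchanges the two signs.

We recall the following facts from \cite{Nak01}, \cite[\S8]{Nak04} and \cite[\S2.2]{Qin}. There are proper maps $\pi^\pm$ from $\cM^\pm(v,w)$ to the affine quotient $\cM_0(w)$. Their fibers have pure cohomology, concentrated in even degrees. Write $\cL^\pm(v,w)$ for the fiber over $0$; the fiber $\cL^+$ is given by $\alpha=0$.

The variety $\cM_0(w)$ has finitely many strata, indexed by vectors $v'$ with $w-Cv'\ge0$. The closure of the stratum $v'$ meets only strata $v''\le v'$. Writing $t$ for the shift, we have
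\begin{equation}\label{eq:decomp}
\pi^\pm_*\C_{\cM^\pm(v,w)}[D(v,w)]=\bigoplus_{v'\le v}a^\pm_{v,v';w}(t)\IC(v',w),\qquad a^\pm_{v,v';w}=a^\pm_{v-v',0;w-Cv'} .
\end{equation}
The coefficients lie in $\N[t^{\pm1}]$ and are invariant under $t\mapsto t^{-1}$, and $a^\pm_{v',v';w}=1$. With commuting variables $y$, put
\[
\sF^\pm_w=\sum_v a^\pm_{v,0;w}(1)\,y^v .
\]

\subsection{Quiver varieties and the basis of $U$}\label{sec:qin}

Following \cite[\S3.1]{Qin}, identify $J$ with the set of indecomposable objects of $D^b(Q)$ modulo $\Sigma^2$. Taking classes identifies $J$, and hence $\hat I=\sigma J$, with $\Phi$.

Qin's ring $R$ is a $\Z[t^{\pm1/2}]$-algebra with a basis $L(v,w)$. Here $w$ is supported at the $\sigma S_i$ and $\sigma\Sigma S_i$, and $v$ is a stratum of $\cM_0(w)$. We call $w-Cv\in\N^{\hat I}=\N^\Phi$ the \emph{label} of $L(v,w)$. We use four results of \cite{Qin}.

\begin{enumerate}
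\item[(R1)] The structure constants lie in $\N[t^{\pm1/2}]$. The product $L(v,w)L(v',w')$ is a power of $t^{1/2}$ times $L(v+v',w+w')$, plus terms $L(u,w+w')$ with $u>v+v'$ (\S3.1).
\item[(R2)] By the restriction formula of \S2.2,
\[
\chi(L(v',w))=\sum_va^+_{v,v';w}(t)X^{(v,w)}
\]
defines an injective homomorphism to a quantum torus. Its product is $X^mX^{m'}=t^{\Omega(m,m')/2}X^{m+m'}$ for an integral skew form $\Omega$.
\item[(R3)] Each index $(v,w)$ is uniquely a sum $(v^+,w^+)+(v^0,w^0)+(v^-,w^-)$ of indices of the following kinds (Proposition 4.3.3). The vector $w^+$ is supported at the $\sigma S_i$, and $v^+$ at non-injective modules. The vectors $w^-,v^-$ are supported at the shifts of these. The index $(v^0,w^0)$ is a sum of copies of the $2|I|$ \emph{Cartan indices}. These have label $0$, and their $v$-parts restrict to the unit vectors on the set of injectives and shifted injectives. Every label occurs, and it determines $(v^\pm,w^\pm)$ (Theorem 2.3.2).
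\item[(R4)] Correspondingly $R=R^+\otimes R^0\otimes R^-$. Over $\Q(t^{1/2})$, the ring $R$ is the Drinfeld double with generators $E_i,F_i,K_i,K_i'$. The Cartan indices give $K_i,K_i'$, and the bases of $R^\pm$ are rescaled dual canonical bases (Theorems 3.1.4--3.1.6).
\end{enumerate}

The dual PBW basis is an integral basis of $R^\pm$. It differs from the PBW basis by units and factors $1-t^{2j}$. So the specialization $t\mapsto q$, $K_iK_i'\mapsto1$ turns $R$ into $U$. The images of the $L(v,w)$ form the basis $\mathbf B$ of $U$.

By (R1)--(R3), the elements of $\mathbf B$ with a given label $m$ differ by units. We write $L_Q(m)$ for any of them. They form a basis of $U$ over $U^0=\bigoplus\Bbbk K_\lambda$.

We also need two properties of the dual canonical basis.

First, let $m$ be supported on positive roots, so that it is a representation of $Q$. Then $L_Q(m)$ is dual to the intersection complex of its orbit \cite[\S9]{HL}. The closure of the conormal bundle of the orbit is an irreducible component of Lusztig's nilpotent variety. The resulting bijection between components and basis elements does not depend on $Q$ \cite{KaS,BK}. The same holds for the negative half.

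Second, for $\beta\in\Phi$ the element $E^Q_\beta=L_Q(e_\beta)$ is, up to a unit, the root vector attached to a reduced word adapted to $Q$ \cite[Theorem 6.1]{HL}. Choose between the two mutually inverse conventions for the $T_i$ in such a way that
\begin{equation}\label{eq:rootvec}
T_i(E^Q_\beta)\sim E^{s_iQ}_{s_i\beta}\qquad\text{for all $\beta\in\Phi$, whenever $i$ is a sink of $Q$.}
\end{equation}

\subsection{Preprojective algebras and spherical objects}

Let $\Pi$ be the preprojective algebra of $\Gamma$ over $\C$. A \emph{graded $\Pi$-module} is a finite-dimensional $J$-graded pair $(V,B)$ with $\mu(B)=0$. We write $\Hom(V,V')_k$ for the $\Pi$-linear maps of degree $k$.

A \emph{$\Pi[\omega]$-module} is a graded $\Pi$-module $V$ together with $\omega\in\End(V)_2$. For $w\in\N^{\hat I}$, let $P_w$ be the graded projective module with $w(i,a)$ generators at $(i,a-1)$.

Let $\cC$ be the derived category of dg modules with finite-dimensional cohomology over the derived preprojective algebra of $\Gamma$. It is $2$-Calabi--Yau, and its Euler form is $(\ ,\ )$. It has a bounded t-structure whose heart consists of the finite-dimensional $\Pi$-modules.

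For each $Q$, this dg algebra is the tensor algebra over $\C Q$ of the bimodule complex which induces $\tau^{-1}$ \cite{Kel}. So $X\in\cC$ has a restriction $x=X|_Q\in D^b(Q)$ equipped with a map $\zeta:\tau^{-1}x\to x$, and every pair $(x,\zeta)$ arises in this way. Moreover, $R\!\Hom(X,X')$ is the fiber of
\begin{equation}\label{eq:fiber}
\partial:R\!\Hom_Q(x,x')\to R\!\Hom_Q(\tau^{-1}x,x'),\qquad f\mapsto\zeta'\circ\tau^{-1}f-f\circ\zeta .
\end{equation}
Let $m_Q(X)\in\N^\Phi$ count the classes of the indecomposable summands of $X|_Q$.

An object $X$ is \emph{spherical} if $\dim\Ext^*(X,X)=2$. Its twist is $\Tw_X(Y)=\mathrm{Cone}(R\!\Hom(X,Y)\otimes X\to Y)$. The twists $\Tw_i$ along the simple modules $S_i$ define an action of $\Br$ on isomorphism classes \cite{ST}. The element $\Delta$ sends $S_i$ to $\Sigma^{-1}S_{i^*}$, where $\alpha_{i^*}=-w_0\alpha_i$. A braid which fixes every $S_i$ is trivial \cite[Theorem 3.1 and its proof]{BT}.

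\section{Automorphisms arising from spherical objects}

\subsection{Constructions and main results}\label{sec:results}

\begin{Def}
A \emph{root element} is an element $\phi(E_i)$ with $\phi\in\Aut(U)$ and $i\in I$. Let $\cE$ be the set of root elements modulo $\sim$. Let $\cS$ be the set of spherical objects of $\cC$ modulo isomorphism and $\Sigma^2$.

A vector $w\in\N^{\hat I}$ is \emph{real} if $\sF^+_{rw}=(\sF^+_w)^r$ for all $r\ge1$. A $\Pi[\omega]$-module $(P_w,\zeta)$ is \emph{rigid} if $[\zeta,-]:\End(P_w)_0\to\End(P_w)_2$ is surjective. We call $w$ \emph{rigid} if such a $\zeta$ exists.
\end{Def}

A rigid $\zeta$ has an open orbit in $\End(P_w)_2$. Hence a rigid module is determined up to isomorphism by $w$.

\begin{Thm}\label{thm:real}
For every orientation $Q$, each root element $a$ is a scalar multiple of an element of $\mathbf B$. Its label $m_Q(a)$ is real.
\end{Thm}

\begin{Thm}\label{thm:rigid}
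Every real vector is rigid.
\end{Thm}

\begin{Thm}\label{thm:sph}
There is a $\Br$-equivariant bijection $\cE\to\cS$ which sends $E_i$ to $S_i$. It sends $a$ to the unique $X\in\cS$ with $m_Q(X)=m_Q(a)$, for any orientation $Q$.
\end{Thm}

\begin{Thm}\label{thm:main}
The group $\cK$ is the kernel of the action of $\Aut(U)$ on $\cE$. Lusztig's automorphisms and the diagram automorphisms induce an isomorphism
\[
(\Br/\langle\Delta^2\rangle)\rtimes\Aut(\Gamma)\xrightarrow{\ \sim\ }\Aut(U)/\cK .
\]
\end{Thm}

\begin{Thm}\label{thm:basis}
Every automorphism of $U$ permutes the lines $\Bbbk L$, $L\in\mathbf B$.
\end{Thm}

\subsection{Examples}

\begin{Eg}[Type $\mathfrak{sl}_2$]
Here $J=\{S,\Sigma S\}$. The element $E$ has $\sF^+=1+y_S$. The Casimir element has label $e_{\sigma S}+e_{\sigma\Sigma S}$ and $\sF^+=1+y_Sy_{\Sigma S}$. This label is not rigid, because $(\C^*)^2$ acts on $\End(P_w)_2=\C^2$ with opposite weights. We have $\cE=\{E,F\}$ and $\Aut(U)/\cK=\Z/2$, in agreement with \cite{AC}.
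\end{Eg}

\begin{Eg}[Type $\mathfrak{sl}_3$]
We have $\Br/\langle\Delta^2\rangle=PSL_2(\Z)$, and the diagram automorphism acts on $\Br$ as conjugation by $\Delta$. Hence $\Aut(U)/\cK\cong PSL_2(\Z)\times\Z/2$. The second factor is generated by the Chevalley involution.
\end{Eg}

\section{Proofs}

\subsection{Newton polytopes}

\begin{Lem}\label{lem:top}
Fix $w$ and an injective homomorphism $\nu:\Z^J\to\R$. For a stratum $v'$, let $\mathrm{top}(v')$ be the vector which maximizes $\nu$ among the $v$ with $a^+_{v,v';w}\neq0$. Then $\mathrm{top}$ is injective, and $a^+_{\mathrm{top}(v'),v';w}=1$.
\end{Lem}

\begin{proof}
Let $\mathbf U=\mathbf U^-\mathbf U^0\mathbf U^+$ be the restricted quantum loop algebra at a primitive $2h$-th root of unity $\epsilon$ \cite{CP}. Let $p_{i,r}$, $r\in\Z$, be the Adams operations of the tautological bundle $V_i$. Nakajima's construction gives the following facts.
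\begin{enumerate}
\item[(a)] The multiplicity spaces in \eqref{eq:decomp} of a connected component of the stratum $v'$ form a simple $\mathbf U$-module $M=\bigoplus M_v$, with $\dim M_v=a^+_{v,v';w}(1)$ \cite[\S\S13--14]{Nak01}, \cite[\S8]{Nak04}.
\item[(b)] The $p_{i,r}$ act on $M$ and commute. On $M_v$, the only eigenvalue of $p_{i,r}$ is $\sum_av(i,a)\epsilon^{ra}$. Elements of $\mathbf U^0$ act by polynomials in the $p_{i,r}$ which depend only on $w$ \cite[\S\S9, 13]{Nak01}.
\item[(c)] The weight space $\mathbf U^\pm_{\pm n\alpha_i}$ acts through the Hecke correspondence of rank $n$. The kernels are a fixed line bundle times arbitrary symmetric Laurent polynomials in the Chern roots of the tautological quotient \cite[\S12.1]{Nak01}.
\end{enumerate}

Suppose that two different strata, with modules $M$ and $M'$, have the same top $v$. Put $N=M\oplus M'$. Let $\cA^0\subset\End(N)$ be generated by the $p_{i,r}$, and let $\cA^\pm$ be the image of $\mathbf U^\pm$.

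By (c), commutators with the $p_{i,r}$ preserve each weight space of $\cA^\pm$. By (b), these spaces are therefore $\Z^J$-graded, where an operator has degree $d$ if it maps each $N_u$ to $N_{u+d}$. It also follows that $\cA=\cA^-\cA^+\cA^0$ is an algebra.

Let $\cA_n$ be the span of the products $fep$, where $p\in\cA^0$, and $f\in\cA^-$, $e\in\cA^+$ have heights with sum at most $n$. For such $f$ and $e$, the relations of $\mathbf U$ give $[f,e]\in\cA_{n-1}$.

We claim that the degree zero part of $\cA_n$ acts on $N_v$ through $\cA^0$. Take $fep$, with $e$ of degree $d$ and $f$ of degree $-d$. If $d=0$, then $e$ and $f$ are scalars. If $\nu(d)>0$, then $e$ kills $N_v$. If $\nu(d)<0$, then $f$ kills $N_v$, so $fep$ acts there as $[f,e]p$. The claim follows by induction on $n$.

The $\cA$-modules $M$ and $M'$ are simple. They are not isomorphic, since their lowest degrees differ. So $\cA=\End(M)\times\End(M')$, and its degree zero part maps onto $\End(M_v)\times\End(M'_v)$. But $\cA^0$ acts on $N_v$ as a commutative local algebra, which is a contradiction.

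The same argument with $N=M$ gives $\dim M_v=1$. Invariance under $t\mapsto t^{-1}$ then gives $a^+_{v,v';w}=1$.
\end{proof}

By (R3), the indices $(v,w)$ span the lattice of the torus in (R2) over $\Q$. Hence the monomials $\chi(K_iK_i')$ are central. Their exponents generate a saturated sublattice. Set these monomials equal to $1$ and specialize $t\mapsto q$. We obtain a homomorphism $\chi:U\to\bT$, where $\bT$ is a quantum torus over $\Bbbk$. Its lattice $\sM$ has rank $|J|+|I|=\dim\mathfrak g$.

For $f\in\bT$, let $\Newt(f)\subset\sM_\R$ be the convex hull of the support of $f$. For $f\in U$, put $\Newt(f)=\Newt(\chi f)$.

\begin{Prop}\label{prop:newton}
The Newton polytope of $L\in\mathbf B$ does not change under the specialization $t\mapsto q$. If $f=\sum c_LL$, then $\Newt(L)\subset\Newt(f)$ whenever $c_L\neq0$. In particular, $\chi$ is injective on $U$.
\end{Prop}

\begin{proof}
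By Lemma \ref{lem:top}, the vertices of $\Newt(L)$ have coefficient $1$. This proves the first claim.

Let $\nu:\sM\to\R$ be injective. Suppose that two elements of $\mathbf B$ have the same $\nu$-maximal exponent. After multiplication by suitable $K_iK_i'$, they lift to basis elements of $R$ with the same $w$ and the same top. So they are equal. Hence there is no cancellation of maximal terms, and $\max\nu(\Newt f)=\max_{c_L\ne0}\max\nu(\Newt L)$. Such $\nu$ are dense.
\end{proof}

\subsection{Proof that root elements are real}

Regard $U$ as a subalgebra of the skew field of fractions $\mathbb D$ of $\bT$. For $0\ne f\in\bT$ and $\nu\in\sM_\R^*$, put $h_f(\nu)=\max\nu(\Newt f)$. This extends to $\mathbb D^\times$, with $h_{fg}=h_f+h_g$ and $h_{f+g}\le\max(h_f,h_g)$. The function $h_f$ is piecewise linear, and its gradient at a generic $\nu$ is the leading exponent of $f$ for $\nu$.

Fix $a=\phi(E_i)$ and put $\sP=\Newt(a)$. We say that $b\in\mathbb D^\times$ has \emph{level} $n$ if $ab=q^nba$. For any group order on $\sM$, the leading exponents then satisfy
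\begin{equation}\label{eq:lead}
\Omega(\mathrm{lead}(a),\mathrm{lead}(b))=n .
\end{equation}

\begin{Lem}\label{lem:game}
There are linear forms $\nu_+,\nu_-$ on $\sM_\R$ such that $h_b(\nu_\pm)=\pm n$ for every $b$ of level $n$. Moreover, the face $\sP_0$ of $\sP$ on which $\nu_+$ is maximal is parallel to a subspace of the radical of $\Omega$.
\end{Lem}

\begin{proof}
Tucker's theorem \cite[Theorem 5]{Tuc} says that a real skew-symmetric matrix $A$ admits a vector $x\ge0$ with $Ax\ge0$ and with all entries of $x+Ax$ positive. Since $x\cdot Ax=0$, the supports of $x$ and $Ax$ are complementary.

Apply this to the matrix of $\Omega$ on the vertices of $\sP$. We get a point $g\in\sP$ such that $\nu_+=\Omega(g,\cdot)$ is nonpositive on $\sP$, and $g$ lies in the relative interior of $\sP_0=\sP\cap\ker\nu_+$.

Let $S$ be the span of $\sP_0-g$, and let $c$ be the support function of $\sP_0-g$. It is invariant under translation by $S^\perp$ and positive outside $S^\perp$.

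Let $b$ have level $n$. For small $\nu$ we have
\[
h_a(\nu_++\nu)=\nu(g)+c(\nu),\qquad h_b(\nu_++\nu)=h_b(\nu_+)+h'(\nu),
\]
where $h'$ is piecewise linear and positively homogeneous, and $\nu_+(\nabla h')=h_b(\nu_+)$. So \eqref{eq:lead} gives, almost everywhere,
\[
\Omega(\nabla c,\nabla h')=\kappa,\qquad\text{where }\kappa=n-h_b(\nu_+).
\]

The vector field $Y=\Omega(\cdot,\nabla h')$ on $\sM_\R^*$ is bounded. Its distributional divergence vanishes because $\Omega$ is skew. Choose a linear projection $\mathrm{pr}$ onto $S^\perp$ and a bump function $\psi$ on $S^\perp$. Put $\psi_\ell=\psi(\mathrm{pr}(\cdot)/\ell)$ and $e=\dim S^\perp$. As $\ell\to\infty$,
\[
0=\int Y\cdot\nabla(e^{-c}\psi_\ell)=-\kappa\int e^{-c}\psi_\ell+O(\ell^{\,e-1}).
\]
The last integral is a positive multiple of $\ell^{\,e}$. Hence $\kappa=0$. The same argument for $-\Omega$ gives $\nu_-$.

Let $m$ be a vertex of $\sP_0$. Order $\sM$ first by $\nu_+$, and then by a generic form chosen so that $\mathrm{lead}(a)=m$. By Lemma \ref{lem:elem}(iv), a nonzero $u\in U$ is a sum of elements of distinct levels. Its leading exponent is that of the summand of largest level $n$. Therefore
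\[
\Omega(m,\mathrm{lead}(u))=n=\Omega(g,\mathrm{lead}(u)).
\]
It remains to see that the $\mathrm{lead}(u)$ span $\sM_\R$. The PBW monomials of degree at most $r$ span a space whose dimension grows like $r^{\dim\mathfrak g}$. This space has as many leading exponents as its dimension, and they lie in a ball of radius $O(r)$. So they cannot all lie in a hyperplane. Thus $m-g$ lies in the radical.
\end{proof}

\begin{Lem}\label{lem:minimal}
Let $r\geq1$ and $0\ne f\in U$. If $\Newt(f)\subset r\sP$, then $f\in\Bbbk^\times a^r$.
\end{Lem}

\begin{proof}
Since $a$ has level $0$, we have $h_f(\nu_\pm)\le rh_a(\nu_\pm)=0$. Write $f$ as a sum of elements of distinct levels. The largest level is $h_f(\nu_+)$ and the smallest is $-h_f(\nu_-)$. So $f$ has level $0$.

The center $Z$ of $\bT$ is the Laurent polynomial ring on the radical of $\Omega$. The $\nu_+$-maximal parts of $f$ and $a^r$ are supported in $r\sP_0$. By Lemma \ref{lem:game}, they equal $pX^m$ and $p'X^m$ for some $m$ and some $p,p'\in Z$. If $p'f-pa^r$ were nonzero, it would have level $0$ and negative degree for $\nu_+$, contrary to Lemma \ref{lem:game}. So $p'f=pa^r$, and we may assume that $p$ and $p'$ are coprime.

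Suppose that $p'$ has a prime factor $\varpi$. Then $\bT/\varpi\bT$ is a quantum torus over the domain $Z/\varpi Z$, so it is a domain, and $a$ vanishes in it. The relation for $[E_i,F_i]$ gives $\phi(K_i)^2=1$ there. But $\phi(K_i)^2$ is a multiple of a non-central monomial. Such a monomial stays non-central modulo $\varpi$, since $q$ is not a root of unity. This is a contradiction.

So we may take $p'=1$. Then $\Newt(p)+r\sP\subset r\sP$, and $p$ is a scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
By Proposition \ref{prop:newton} and Lemma \ref{lem:minimal}, each basis element occurring in $a$ is proportional to $a$. So $a$ is proportional to the image of some $L(v,w)$.

Expand $L(v,w)^r$ in $R$. The structure constants and the characters have nonnegative coefficients. So each $L(u,rw)$ which occurs has its Newton polytope in $r\sP$, and its image in $U$ is proportional to $a^r$. By (R1), only $L(rv,rw)$ occurs, and its coefficient is a power of $t^{1/2}$. Taking characters at $t=1$ and using \eqref{eq:decomp}, we see that $w-Cv$ is real.
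\end{proof}

\subsection{Proof that real vectors are rigid}

For a complex variety $X$, put
\[
[X]=\sum_{j,k}(-1)^k\dim\gr^W_jH^k_c(X)\,t^j .
\]
This polynomial is additive and multiplicative. If $X\ne\emptyset$, it has degree $2\dim X$ and positive leading coefficient. For the fibers of $\pi^\pm$ it is the Poincar\'e polynomial.

Let $\Lambda_d$ be the variety of graded $\Pi$-modules of dimension $d$. Fix a real vector $w$, and put
\[
\theta(d)=(w|d)_{-1}-(d|w)_{-1}.
\]
The \emph{slope} of $d\ne0$ is $\theta(d)/|d|$.

\begin{Lem}\label{lem:negative}
If $d\ne0$ and $y^d$ occurs in $\sF^\pm_w$, then $\pm\theta(d)<0$.
\end{Lem}

\begin{proof}
We first show that $\sF^-_{rw}=(\sF^-_w)^r$. For $u\in\N^{\hat I}$, let $\mathsf G^\pm_u$ be the generating polynomial of the Euler characteristics of the $\cL^\pm(v,u)$. Torus localization gives $\mathsf G^\pm_{u+u'}=\mathsf G^\pm_u\mathsf G^\pm_{u'}$.

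Take stalks at $0$ in \eqref{eq:decomp} and invert the resulting unitriangular system. This gives $\sF^\pm_u=\sum_vc_{v,u}y^v\mathsf G^\pm_{u-Cv}$, with integers $c_{v,u}$ that do not depend on the sign. Hence
\[
\sF^\pm_{rw}-(\sF^\pm_w)^r=\sum_vc_vy^v\mathsf G^\pm_{rw-Cv},
\]
with the same $c_v$ for both signs. Each $\mathsf G^\pm_u$ has constant term $1$, so this sum vanishes exactly when all $c_v$ vanish. This proves the assertion. By transposition, it now suffices to treat the sign $+$.

Suppose that $\theta(d)\ge0$, and put $k=(d|w)_{-1}$. Let $\Lambda'\subset\Lambda_d$ consist of the modules with no nonzero submodule supported on $\{x\in J:w(\sigma x)=0\}$. Then $\cL^+(d,rw)$ is the quotient by $G_d$ of an open subset of $\Lambda'\times\C^{rk}$. This subset contains all pairs $(B,\beta)$ such that $\beta$ is injective at every $x$ with $w(\sigma x)\neq0$. So its complement has codimension tending to infinity with $r$, and
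\[
t^{-2rk}[\cL^+(d,rw)]\longrightarrow[\Lambda']/[G_d]\quad\text{in }\Z((t^{-1})).
\]

Since $D(d,rw)\ge2rk-\langle d,d\rangle$, the sum of the Betti numbers of $\cL^+(d,rw)$ in degrees at least $D(d,rw)$ is bounded in $r$. By \eqref{eq:decomp} and the symmetry $t\mapsto t^{-1}$, the number $a^+_{d,0;rw}(1)$ is at most twice this sum. But it is the coefficient of $y^d$ in $(\sF^+_w)^r$, which is at least $r$ if $y^d$ occurs in $\sF_w^+$.
\end{proof}

\begin{Lem}\label{lem:nilpotent}
For every $r$, each element of $\End(P_{rw})_2$ is nilpotent.
\end{Lem}

\begin{proof}
Such an element maps the top of $P_{rw}$ at $(i,a)$ to its top at $(i,a+2)$. So it suffices to show that, for each $i$, some $w_a=w(i,a)$ with $(i,a)\in\hat I$ vanishes.

Suppose that all $w_a$ are positive. Let $d$ be the sum of all $e_{i,a}$ with $(i,a)\in J$. Then $\theta(d)=0$. The variety $\cM^+(d,w)$ is the total space of the bundle
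\[
\bigoplus_a\mathcal Hom\big(W(i,a)/\mathcal O_a(-1),\ \mathcal O_{a-2}(-1)\big)\quad\text{over}\quad\cL^+(d,w)=\prod_a\mathbb P(W(i,a)).
\]
Its rank equals the dimension $n$ of the base. Let $\eta_a$ be the hyperplane classes. Up to sign, the Euler number of the bundle is
\[
\int\prod_a\sum_{j=0}^{w_a-1}\eta_{a-2}^{\,j}\,\eta_a^{\,w_a-1-j}>0 .
\]
So the intersection map $H_{2n}(\cL^+)\to H^{2n}(\cL^+)$ is nonzero. It is the map from the costalk to the stalk at $0$ of the complex \eqref{eq:decomp}. On cohomology, that map vanishes on every summand not supported at $0$. Hence $a^+_{d,0;w}\neq0$, which contradicts Lemma \ref{lem:negative}.
\end{proof}

Put $\{d,u\}=\langle d,u\rangle-\langle u,d\rangle$. Consider formal series over $\Q(t)$ in symbols $Y^d$, $d\in\N^J$, with $Y^dY^u=t^{\{d,u\}}Y^{d+u}$. Adjoin $z$ with $Y^dz=t^{2\theta(d)}zY^d$, and put $z_u=t^{-\theta(u)}Y^uz$. Then
\begin{equation}\label{eq:zu}
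Y^dz_u=t^{\theta(d)+\{d,u\}}z_{d+u},\qquad z_uY^d=t^{-\theta(d)-\{d,u\}}z_{d+u}.
\end{equation}
Define
\[
\bE=\sum_dt^{\langle d,d\rangle}\frac{[\Lambda_d]}{[G_d]}Y^d,\qquad\bF^\pm=\sum_va^\pm_{v,0;w}(t)\,z_v .
\]

\begin{Lem}\label{lem:wall}
We have $\bE\,\bF^+=\bF^-\,\bE$.
\end{Lem}

\begin{proof}
Fix $p\in\cM_0(w)$. Let $X_p(v)$ be the variety of all triples of dimension $(v,w)$ which map to $p$. Let $\cM^\pm_p(v)$ be the fiber of $\cM^\pm(v,w)$ over $p$.

A triple has a largest subrepresentation $V'$ inside $\ker\beta$. It is a $\Pi$-module, say of dimension $d$. The quotient $V''$ is a stable triple, say of dimension $u$. Since $V'$ is nilpotent, $V''$ has the same image in $\cM_0(w)$.

Given $V'$ and $V''$, the remaining components $V''\to V'$ of $B$ and $W\to V'$ of $\alpha$ satisfy $(u|d)_{-2}$ linear equations. These are independent. Indeed, a relation among them is a map $V'\to V''$ of degree $2$ which commutes with $B$ and has image in $\ker\beta$, and such a map vanishes by stability. Hence
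\[
\frac{[X_p(v)]}{[G_v]}=\sum_{d+u=v}t^{2(w|d)_{-1}-2\langle u,d\rangle}\frac{[\Lambda_d]}{[G_d]}[\cM^+_p(u)].
\]
Dually, the same formula holds with $\cM^-_p(u)$ and the exponent $2(d|w)_{-1}-2\langle d,u\rangle$.

Multiply by $t^{-D(v,w)}z_v$, sum over $v$, and use \eqref{eq:zu}. We obtain $\bE\,\mathbb S^+_p=\mathbb S^-_p\,\bE$, where
\[
\mathbb S^\pm_p=\sum_vt^{-D(v,w)}[\cM^\pm_p(v)]z_v=\sum_{v'}Z_{v',p}(t)\sum_va^\pm_{v,v';w}(t)z_v .
\]
Here $Z_{v',p}$ is the Poincar\'e polynomial of the stalk of $\IC(v',w)$ at $p$. Choose one point $p$ in each stratum. The matrix $(Z_{v',p})$ is triangular, invertible and independent of the sign. So the identity holds for each $v'$ separately, and in particular for $v'=0$.
\end{proof}

\begin{Lem}\label{lem:gap}
There is a rational number $\delta>0$ such that no semistable $\Pi[\omega]$-module has slope strictly between $0$ and $\delta$.
\end{Lem}

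\begin{proof}
(i) By Lemma \ref{lem:negative}, we can choose $\delta$ with $\theta(d)\ge\delta|d|$ on the support of $\sF^-_w$. We have $Y^dz-zY^d=(t^{\theta(d)}-t^{-\theta(d)})z_d$. So, again by Lemma \ref{lem:negative}, we can solve recursively
\[
\bF^+=\Psi_+^{-1}z\Psi_+,\qquad\bF^-=\Psi_-z\Psi_-^{-1},
\]
where $\Psi_\pm$ has constant term $1$ and is supported on the monoid generated by the support of $\sF^\pm_w$.

By Lemma \ref{lem:wall}, the series $\Psi_0=\Psi_-^{-1}\bE\Psi_+^{-1}$ commutes with $z$. So it is supported on $\ker\theta$. Thus $\bE=\Psi_-\cdot\Psi_0\Psi_+$, where the first factor involves only slopes $\ge\delta$ and the second only slopes $\le0$.

Any series with constant term $1$ is uniquely a product, in decreasing order of $\rho$, of series with constant term $1$ that involve only the slope $\rho$. Let $\bE_\rho$ be these factors for $\bE$. We have shown that $\bE_\rho=1$ for $0<\rho<\delta$.

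(ii) We now interpret $\bE_\rho$. Let $\Rep_d$ be the space of pairs $(B,\omega)$ with no relations, where $\omega$ has degree $2$ and preserves the $I$-grading. These are representations of a quiver with Euler form
\[
\langle u,d\rangle'=(u|d)_0-b(u,d)-(u|d)_2,
\]
whose antisymmetrization is again $\{\ ,\ \}$. The critical points of $f=\mathrm{tr}(\omega\mu(B))$ are the $\Pi[\omega]$-modules. The function $f$ has weight one for the $\C^*$-action which scales $\omega$.

For a function $f$ of weight one on a $\C^*$-variety $X$, put $[X,f]=[f^{-1}(0)]-[f^{-1}(1)]$. Since $f^{-1}(\C^*)\cong f^{-1}(1)\times\C^*$, we have $[X\times X',f+f']=[X,f][X',f']$. As $f$ is linear in $\omega$,
\[
t^{\langle d,d\rangle'}[\Rep_d,f]=t^{\langle d,d\rangle}[\Lambda_d].
\]
The function $f$ is additive on extensions. So the Harder--Narasimhan stratification gives, as in \cite{Rei},
\[
\bE_\rho=1+\sum_{d\text{ of slope }\rho}t^{\langle d,d\rangle'}\frac{[\Rep_d^{ss},f]}{[G_d]}Y^d .
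\]

For $d$ of slope $\rho$, let $\cN_d$ be the moduli space of the following pairs $(V,s)$. The representation $V$ is semistable of dimension $d$, and $s\in V$ is a nonzero vector lying in no proper subrepresentation of slope $\rho$. The variety $\cN_d$ is smooth, and it is projective over the affine quotient of $\Rep_d$ \cite[\S3]{ER}.

Any vector of a semistable representation of slope $\rho$ lies in a smallest subrepresentation which is zero or has slope $\rho$. Stratifying by its dimension gives
\[
\bE_\rho\big|_{Y^d\mapsto t^{2|d|}Y^d}=\Big(1+\sum_dt^{\langle d,d\rangle'}[\cN_d,f]Y^d\Big)\bE_\rho .
\]
So $[\cN_d,f]=0$ whenever $0<\rho<\delta$.

(iii) The $\C^*$-action on the affine quotient has nonnegative weights. Hence every point of $\cN_d$ has a limit at $0$. By Bia\l ynicki-Birula's theorem, $\cN_d$ is a disjoint union of affine bundles, of ranks $r_F$, over the fixed components $F$.

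On each fiber, $f$ has weight one and so is a linear form. This form vanishes exactly when the fixed point is critical. Therefore
\[
[\cN_d,f]=\sum_Ft^{2r_F}[F\cap\mathrm{Crit}(f)].
\]
Each nonzero term has positive leading coefficient, and the limit of a critical point is critical. So $[\cN_d,f]=0$ implies that $f$ has no critical point on $\cN_d$.

If there is a semistable $\Pi[\omega]$-module of slope $\rho$, there is a stable one. With any nonzero vector, it gives a critical point on some $\cN_d$. This excludes $0<\rho<\delta$.
\end{proof}

For $\zeta\in\End(P_{rw})_2$ and a $\Pi[\omega]$-module $V$, consider the complex
\[
C_\zeta(V):\quad\Hom(P_{rw},V)_0\to\Hom(P_{rw},V)_2,\qquad g\mapsto\omega g-g\zeta,
\]
in degrees $0$ and $1$. It is an exact functor of $V$, and its Euler characteristic is $r\theta(\dim V)$. Its $H^0$ is the space of morphisms $(P_{rw},\zeta)\to V$.

Let $\cA$ be the category of $\Pi[\omega]$-modules with $\omega$ nilpotent. Its Grothendieck group is $\Z^J$. Let $\cT$ and $\cF$ consist of the objects whose Harder--Narasimhan slopes are all $>0$, respectively all $\le0$. They form a torsion pair.

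\begin{Lem}\label{lem:generic}
Fix $V\in\cA$. Let $r$ be large and $\zeta$ generic. If $V\in\cT$, then $H^1C_\zeta(V)=0$. If $V\in\cF$, then $H^0C_\zeta(V)=0$.
\end{Lem}

\begin{proof}
Consider the pairs $(\zeta,g)$ with $\omega g=g\zeta$. The image $V'$ of $g$ is a $\Pi[\omega]$-submodule. Fix a surjection $g$ onto $V'$. Since $P_{rw}$ is projective, the condition on $\zeta$ has codimension $\dim\Hom(P_{rw},V')_2$. Counting dimensions, we get for generic $\zeta$
\[
\dim H^0C_\zeta(V)\le\max_e\big(r\theta(e)+\dim\Gr_e(V)\big),
\]
where $e$ runs through the dimension vectors of submodules of $V$.

If $V\in\cT$, then $\theta(e)<\theta(\dim V)$ for all proper submodules. For large $r$ the bound is $r\theta(\dim V)$, so $H^1=0$.

If $V\in\cF$, we may assume by exactness that $V$ is stable. Then $\theta(\dim V)\le0$, and $\theta(e)<0$ for all proper nonzero submodules. For large $r$ the bound is $0$.
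\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\cH\subset D^b(\cA)$ be the tilted heart generated by $\Sigma\cF$ and $\cT$. By Lemma \ref{lem:gap}, the rational linear form $\theta-\frac\delta2|\cdot|$ is positive on all nonzero objects of $\cH$. So all objects of $\cH$ have finite length. Its simple objects form a basis of $\Z^J$. Hence there are finitely many, and each lies in $\cT$ or in $\Sigma\cF$.

Take $r$ large and $\zeta$ generic. By Lemma \ref{lem:generic}, the triangle functor $C_\zeta$ sends these simple objects, and hence all of $\cH$, to degree $0$. So $H^0C_\zeta$ vanishes on $\cF$, and $H^1C_\zeta$ vanishes on $\cT$.

The module $M_r=(P_{rw},\zeta)$ lies in $\cA$ by Lemma \ref{lem:nilpotent}. It has no nonzero map to $\cF$, so it lies in $\cT$. Thus $H^1C_\zeta(M_r)=0$, which says that $M_r$ is rigid.

The modules $M_r^{\oplus(r+1)}$ and $M_{r+1}^{\oplus r}$ are rigid and have the same underlying $\Pi$-module. So they are isomorphic. By the Krull--Schmidt theorem, $M_r\cong M^{\oplus r}$ for some $M$. This $M$ is rigid, and its underlying $\Pi$-module is $P_w$.
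\end{proof}

\subsection{Proof of the correspondence with spherical objects}

\begin{Lem}\label{lem:lift}
Let $m\in\N^\Phi$ be rigid, and assume that $\sum m(\beta)\beta$ is a root. Then $m=m_Q(X)$ for some spherical object $X$.
\end{Lem}

\begin{proof}
Let $M$ be the rigid module on $P_m$. We first lift its $\Z/2h$-grading to a $\Z$-grading; compare \cite{KMV}. For $s\in\C^*$, multiply $B$ by $s^{-1}$ and $\omega$ by $s^2$. The result is a rigid module on a projective with the same top, so it is isomorphic to $M$.

The group of all these isomorphisms maps onto $\C^*$ with connected kernel $\Aut(M)$. So this map has a section. The section gives a $\Z$-grading in which $B$ has degree $-1$ and $\omega$ has degree $2$. The difference of the two gradings modulo $2h$ splits $M$ into direct summands. After shifting these summands, we obtain a lift $\widetilde M$.

Rigidity of $M$ now says that $g\mapsto\omega g-g\omega$ maps $\End_\Pi(\widetilde M)_{2hk}$ onto $\End_\Pi(\widetilde M)_{2hk+2}$ for every $k$.

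By Happel's theorem \cite{Hap}, $\Z$-graded projective $\Pi$-modules of our parity are equivalent to $D^b(Q)$, with the shift by $2$ corresponding to $\tau$. So $\widetilde M$ gives a pair $(x,\zeta:\tau^{-1}x\to x)$ such that the summands of $x$ are counted by $m$. Let $X\in\cC$ have this underlying pair. Write $\partial^n$ for the map \eqref{eq:fiber} in cohomological degree $n$, with $X'=X$.

The pair underlying $\Sigma^{2k}X$ is rigid, and $\Sigma^{2k}x\cong\tau^{-hk}x$. By uniqueness of the open orbit, this pair corresponds to a shift of $\widetilde M$ by $\pm2hk$. So $\partial^{2k}$ is surjective for every $k$.

Let $k_n$ and $c_n$ be the dimensions of the kernel and cokernel of $\partial^n$, and put $e_n=k_n-c_{1-n}$. Serre duality in $D^b(Q)$ gives $k_n-c_n=c_{1-n}-k_{1-n}$, that is, $e_n=-e_{1-n}$. We have $\dim\Ext^n(X,X)=k_n+c_{n-1}$, so Serre duality in $\cC$ gives $e_n=e_{2-n}$. Since $e_n$ has finite support, it vanishes.

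It follows that $\Ext^{\mathrm{odd}}(X,X)=0$. The class of $X$ is a root, so $\dim\Ext^*(X,X)=2$.
\end{proof}

We say that a root element $a$ \emph{represents} a spherical object $X$ if $m_Q(a)=m_Q(X)$.

\begin{Lem}\label{lem:orient}
This condition does not depend on $Q$.
\end{Lem}

\begin{proof}
Write $m_Q(a)=m_++m_-$ according to the signs of the roots. We claim that
\begin{equation}\label{eq:gr}
a\sim L_Q(m_+)L_Q(m_-)\quad\text{in }\gr U .
\end{equation}
Let $(v,w)=(v^+,w^+)+(v^-,w^-)$ be the corresponding index. Let $u=u^++u^-$ vanish at the injectives and the shifted injectives. No arrow joins the support of $(u^+,w^+)$ to that of $(u^-,w^-)$. So $\cM^+(u,w)$ and its affine quotient are products, and
\[
a^+_{u,v;w}=a^+_{u^+,v^+;w^+}\,a^+_{u^-,v^-;w^-}.
\]
Thus, at $t=1$, the characters of $L(v,w)$ and $L(v^+,w^+)L(v^-,w^-)$ agree at all such $u$. By positivity, every other basis element in this product has a nonzero Cartan part in (R3). Its degree is therefore less than $|w|$. This proves \eqref{eq:gr}.

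By \eqref{eq:gr} and Section \ref{sec:qin}, the element $a$ determines two components $Z_\pm(a)$ of Lusztig's nilpotent varieties, independently of $Q$. For each $Q$, they are the closures of the conormal bundles attached to $m_\pm$.

For $X$, consider the spectral sequence
\[
E_2^{p,n}=\bigoplus_k\Ext^p_{\cC}(H^kX,H^{k+n}X)\Rightarrow\Ext^{p+n}(X,X).
\]
It is concentrated in $0\le p\le2$, so the column $p=1$ survives. Hence the $\Pi$-modules $H^{\mathrm{ev}}X$ and $H^{\mathrm{odd}}X$ have no self-extensions. Each has an open orbit and so lies on a unique component $Z_\pm(X)$. For each $Q$, this component is the closure of the conormal bundle attached to the restriction of the module to $Q$.

So the condition says that $Z_\pm(a)=Z_\pm(X)$, which does not involve $Q$.
\end{proof}

For a $\Pi$-module $Y$, the object $\Tw_iY$ has cohomology in degrees $0$ and $1$. The module $H^1\Tw_iY$ is the largest quotient of $Y$ which is a sum of copies of $S_i$. The module $H^0\Tw_iY$ is the reflection of $Y$, whose space at $i$ is $\ker(\bigoplus_{a_{ij}=-1}Y_j\to Y_i)$; see \cite[\S2]{BK}.

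\begin{Lem}\label{lem:equiv}
If $a$ represents $X$, then $T_i^{\pm1}a$ represents $\Tw_i^{\pm1}X$.
\end{Lem}

\begin{proof}
Choose $Q$ with a sink at $i$, and put $Q'=s_iQ$. By Lemma \ref{lem:orient}, it suffices to prove
\[
m_{Q'}(\Tw_iX)=s_i\,m_Q(X),\qquad m_{Q'}(T_ia)=s_i\,m_Q(a)
\]
for all $X$ and all root elements $a$.

There are exact sequences
\[
0\to H^1\Tw_i(H^{k-1}X)\to H^k\Tw_iX\to H^0\Tw_i(H^kX)\to0 .
\]
They split over $Q'$, where $S_i$ is injective. Over $Q'$, the last term is the Bernstein--Gelfand--Ponomarev reflection of $H^kX|_Q$. The first term counts the summands $S_i$ of $H^{k-1}X|_Q$. This gives the first formula.

Put $m'\le m$ if $m-m'\in C\N^J$. This is a partial order, since the Cartan matrix is invertible. The reflection functor identifies the Auslander--Reiten quivers of $D^b(Q)$ and $D^b(Q')$. So $s_i$ identifies the orders for $Q$ and $Q'$.

Order $\Phi$ arbitrarily and form the monomials $E^m=\prod_\beta(E^Q_\beta)^{m(\beta)}$. By (R1),
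\[
E^m\in U^\times L_Q(m)+\sum_{m'<m}U^0L_Q(m').
\]
So the $E^m$ form a $U^0$-basis, and $m_Q(a)$ is the largest $m$ which occurs in the expansion of $a$. By \eqref{eq:rootvec}, $T_i$ sends this basis, up to units, to a basis of the same kind for $Q'$. As $T_ia$ is again a root element, the second formula follows.
\end{proof}

\begin{Lem}[cf. \cite{IU,BDL,HW}]\label{lem:reduce}
Let $0\ne Y\in\cC$ satisfy $\Ext^{<0}(Y,Y)=0$. Then some braid sends $Y$ to a shift of a module. If $Y$ is spherical, some braid sends it to an even shift of a simple module.
\end{Lem}

\begin{proof}
After a shift, the extreme nonzero cohomology modules of $Y$ lie in degrees $0$ and $n$. Suppose that $n>0$. Then $\Hom(H^nY,H^0Y)=\Ext^{-n}(Y,Y)=0$. Choose $S_i\subset H^0Y$. Then $\Hom(H^nY,S_i)=0$, so $\Tw_iY$ again has cohomology in degrees $[0,n]$. Repeat this as long as $H^0$ is nonzero. We obtain objects $Y_r=\Tw_{i_r}Y_{r-1}$ with $\Hom(S_{i_r},Y_{r-1})\neq0$.

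We claim that the word $i_1\dots i_r$ is reduced. Otherwise take the first $r$ for which it is not. By the braid relations, $Y_{r-1}=\Tw_{i_r}Y'$, where $Y'$ is the image of $Y$ under a positive braid. So $Y'$ has cohomology in degrees $\ge0$. Then $\Hom(S_{i_r},Y_{r-1})=\Hom(\Sigma S_{i_r},Y')=0$, a contradiction.

The process therefore stops, and the cohomological amplitude has decreased. This proves the first statement.

If $Y$ is a spherical module which is not simple and $S_i\subset Y$, then $\Hom(Y,S_i)=0$. So $\Tw_iY$ is a module. The same process stops at a simple module $S_k$. Finally, $\Tw_kS_k=\Sigma^{-1}S_k$ corrects the parity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sph}]
Let $a$ be a root element. Its label is rigid by Theorems \ref{thm:real} and \ref{thm:rigid}. Its weight $\sum m_Q(a)(\beta)\beta$ is a root by Lemma \ref{lem:elem}(i). So $a$ represents some spherical $X$, by Lemma \ref{lem:lift}.

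Suppose that $a$ also represents $X'$. Choose $b\in\Br$ such that $bX$ is an even shift of $S_k$. By Lemma \ref{lem:equiv}, $m_Q(bX')=m_Q(S_k)$. So $bX'$ is also an even shift of $S_k$, and $X=X'$ in $\cS$.

We obtain a map $\cE\to\cS$. It is equivariant by Lemma \ref{lem:equiv}, injective by Theorem \ref{thm:real}, and surjective by Lemma \ref{lem:reduce}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) An element of $\mathbf B$ is homogeneous for the weight. It is also an eigenvector of the sign changes in \eqref{eq:twist}, since these come from the grading of $R$ by $w$. So Cartan twists multiply it by a unit. By Theorem \ref{thm:real}, $\cK$ acts trivially on $\cE$. By Lemma \ref{lem:elem}(ii), it is the whole kernel of the action.

(ii) Let $\Aut(U)$ act on $\cS$ through Theorem \ref{thm:sph}. Fix $\phi\in\Aut(U)$ and put $X_j=\phi(S_j)$. By Lemma \ref{lem:elem}(i), the classes of the $X_j$ form a simple system with Cartan matrix $(a_{ij})$. We show that
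\begin{equation}\label{eq:config}
\dim\Ext^*(X_i,X_j)=-a_{ij}\qquad(i\ne j).
\end{equation}

Choose $b\in\Br$ with $bX_j=S_k$ in $\cS$. Then $T_b\phi(E_j)\sim E_k$. By Lemma \ref{lem:elem}(iii), the permutation $b\phi$ of $\cS$ conjugates $\Tw_j$ to $\Tw_k$. Therefore
\begin{equation}\label{eq:conj}
\phi\Tw_j\phi^{-1}=b^{-1}\Tw_kb=\Tw_{X_j}\quad\text{on }\cS .
\end{equation}

Let $r=\dim\Ext^*(X_i,X_j)$, and suppose that $r>0$. The composition map
\[
\Ext^*(X_j,X_i)\otimes\Ext^*(X_i,X_j)\to\Ext^*(X_i,X_i)
\]
has rank one. Indeed, its image contains $\Ext^2(X_i,X_i)$ by Serre duality, and it misses the identity because $X_i$ is not a shift of $X_j$. The triangle defining the twist then gives
\[
\dim\Ext^*(X_i,\Tw_{X_j}X_i)=r^2 .
\]

If $a_{ij}=0$, then $\Tw_jS_i=S_i$. By \eqref{eq:conj}, $\Tw_{X_j}X_i=X_i$ in $\cS$. Since $r^2=2$ is impossible, $r=0$.

If $a_{ij}=-1$, then $r>0$ by the Euler form, and $\Tw_jS_i=\Tw_i^{-1}S_j$. By \eqref{eq:conj}, $\Tw_{X_j}X_i=\Tw_{X_i}^{-1}X_j$ in $\cS$. Hence $r^2=r$, and $r=1$. This proves \eqref{eq:config}.

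(iii) For adjacent $i,j$, the line $\Ext^*(X_i,X_j)$ lies in odd degree. Since $\Gamma$ is a tree, we can choose even shifts of the $X_j$ for which all these degrees equal $1$. Then $\bigoplus X_j$ has no negative self-extensions.

By Lemma \ref{lem:reduce}, there are $b\in\Br$ and $n\in\Z$ such that all $\Sigma^{-n}bX_j$ are modules. Their classes form a simple system of positive roots, so they are the simple roots. Replacing $b$ by $\Delta b$ if $n$ is odd, we get $bX_j=S_{\varrho(j)}$ in $\cS$, for some $\varrho\in\Aut(\Gamma)$.

Thus $\varrho^{-1}T_b\phi(E_j)\sim E_j$ for all $j$. By Lemma \ref{lem:elem}(ii), $\varrho^{-1}T_b\phi\in\cK$. So $\Br\rtimes\Aut(\Gamma)\to\Aut(U)/\cK$ is surjective.

(iv) The element $\Delta^2$ fixes every $S_j$ in $\cS$, so it lies in the kernel of this map. Conversely, suppose that $T_b\varrho\in\cK$. On weights, $\varrho$ is then an element of the Weyl group, so $\varrho=1$. Hence $bS_j\cong\Sigma^{2n_j}S_j$ for all $j$. Since $b$ preserves the degree of $\Ext^1(S_i,S_j)$ and $\Gamma$ is connected, all $n_j$ equal some $n$. Then $\Delta^{2n}b$ fixes every $S_j$, and $b=\Delta^{-2n}$ by \cite{BT}.
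\end{proof}

\section{Invariance of the basis}\label{sec:basis}

Lu and Pan \cite{LP} prove that Qin's basis of the localized Drinfeld double does not depend on the orientation $Q$, and that it is permuted by the braid group action. Their normalization of this action differs from ours by Cartan twists, and possibly by $T_i\mapsto T_i^{-1}$. These statements hold over $\Z[t^{\pm1/2}]$, so they specialize to $U$.

\begin{proof}[Proof of Theorem \ref{thm:basis}]
By Theorem \ref{thm:main}, it suffices to consider three kinds of automorphisms. A Cartan twist sends $L\in\mathbf B$ to a scalar multiple of some $K_\lambda L$, and this is proportional to an element of $\mathbf B$. A diagram automorphism $\varrho$ sends the basis constructed from $Q$ to the basis constructed from $\varrho(Q)$, which is the same basis. The $T_i$ permute the lines $\Bbbk L$ by the result just recalled.
\end{proof}

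Thus all systems of Chevalley generators of $U$ define the same basis, up to scalars.

\begin{thebibliography}{CMMM}

\bibitem[AC]{AC} J.~Alev and M.~Chamarie, \emph{D\'erivations et automorphismes de quelques alg\`ebres quantiques}, Comm. Algebra \textbf{20} (1992).

\bibitem[Asa]{Asa} S.~Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. \textbf{381} (2021).

\bibitem[BDL]{BDL} A.~Bapat, A.~Deopurkar and A.~Licata, \emph{Spherical objects and stability conditions on 2-CY quiver categories}, Math. Z. \textbf{303} (2023).

\bibitem[BK]{BK} P.~Baumann and J.~Kamnitzer, \emph{Preprojective algebras and MV polytopes}, Represent. Theory \textbf{16} (2012).

\bibitem[BBS]{BBS} K.~Behrend, J.~Bryan and B.~Szendr\H{o}i, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. \textbf{192} (2013).

\bibitem[BG]{BG} A.~Berenstein and J.~Greenstein, \emph{Double canonical bases}, Adv. Math. \textbf{316} (2017).

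\bibitem[BT]{BT} C.~Brav and H.~Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. \textbf{351} (2011).

\bibitem[Bri]{Bri} T.~Bridgeland, \emph{Quantum groups via Hall algebras of complexes}, Ann. of Math. \textbf{177} (2013).

\bibitem[CP]{CP} V.~Chari and A.~Pressley, \emph{Quantum affine algebras at roots of unity}, Represent. Theory \textbf{1} (1997).

\bibitem[CMMM]{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel and G.~Muller, \emph{Valuative independence and cluster theta reciprocity}, preprint, 2025.

\bibitem[CM]{CM} W.~Chin and I.~Musson, \emph{The coradical filtration for quantized enveloping algebras}, J. London Math. Soc. \textbf{53} (1996).

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. Amer. Math. Soc. \textbf{348} (1996).

\bibitem[Dro]{Dro} J.~Droschl, \emph{Socle formulas and pole orders in type A via vanishing cycles}, arXiv:2612.02107.

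\bibitem[ER]{ER} J.~Engel and M.~Reineke, \emph{Smooth models of quiver moduli}, Math. Z. \textbf{262} (2009).

\bibitem[GS]{GS} C.~Geiss and J.~Schr\"oer, \emph{Extension-orthogonal components of preprojective varieties}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[Hap]{Hap} D.~Happel, \emph{On the derived category of a finite-dimensional algebra}, Comment. Math. Helv. \textbf{62} (1987).

\bibitem[HW]{HW} W.~Hara and M.~Wemyss, \emph{Spherical and semibrick classifications}, arXiv:2205.11552.

\bibitem[HL]{HL} D.~Hernandez and B.~Leclerc, \emph{Quantum Grothendieck rings and derived Hall algebras}, J. Reine Angew. Math. \textbf{701} (2015).

\bibitem[IU]{IU} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.

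\bibitem[KaS]{KaS} M.~Kashiwara and Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. \textbf{89} (1997).

\bibitem[Kel]{Kel} B.~Keller, \emph{Deformed Calabi--Yau completions}, J. Reine Angew. Math. \textbf{654} (2011).

\bibitem[KMV]{KMV} B.~Keller, D.~Murfet and M.~Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. \textbf{147} (2011).

\bibitem[KoS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[LM]{LM} E.~Lapid and A.~M\'inguez, \emph{Conjectures and results about parabolic induction of representations of $\mathrm{GL}_n(F)$}, Invent. Math. \textbf{222} (2020).

\bibitem[LP]{LP} M.~Lu and X.~Pan, \emph{Dual canonical bases of quantum groups and $\imath$quantum groups I: Hall algebras}, arXiv:2504.19073, and its sequel (part II).

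\bibitem[Lus]{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Nak01]{Nak01} H.~Nakajima, \emph{Quiver varieties and finite-dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[Nak04]{Nak04} H.~Nakajima, \emph{Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras}, Ann. of Math. \textbf{160} (2004).

\bibitem[Qin]{Qin} F.~Qin, \emph{Quantum groups via cyclic quiver varieties I}, Compos. Math. \textbf{152} (2016).

\bibitem[Rei]{Rei} M.~Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. \textbf{152} (2003).

\bibitem[Sak]{Sak} H.~Sakamoto, \emph{Monoidal analog of cluster-tilting theory and monoidal reachability of acyclic cluster algebras}, arXiv:2611.34918.

\bibitem[ST]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

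\bibitem[Tuc]{Tuc} A.~W.~Tucker, \emph{Dual systems of homogeneous linear relations}, in: Linear inequalities and related systems, Ann. of Math. Stud. \textbf{38}, 1956.

\bibitem[Yak]{Yak} M.~Yakimov, \emph{Rigidity of quantum tori and the Andruskiewitsch--Dumas conjecture}, Selecta Math. \textbf{20} (2014).

\end{thebibliography}

\end{document}
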